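# The groups $G_2(p^2)$ and $G_2(p^3)$ as regular Galois groups over $\mathbb Q$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the regular inverse Galois problem over $\mathbb Q$ for the simple groups $G_2(p^2)$ and $G_2(p^3)$, for explicit sets of primes $p$ of densities $7/8$ and $8/9$. Boalch and Paluba used octonions to identify triples of elements of order three in $G_2(\mathbb C)$ with points of Fricke cubic surfaces. We carry this identification to characteristic $p$ and show that, at the torsion points of Cayley's cubic, it is Galois equivariant. This turns rational torsion points of elliptic curves into $G_2(q)$-covers of the line.

## 1. Introduction

A finite group is *regular over* a field $k$ if it is the Galois group of an extension $L/k(t)$ with $k$ algebraically closed in $L$. The regular inverse Galois problem asks whether every finite group is regular over $\mathbb Q$. By Hilbert's irreducibility theorem, such a group is a Galois group over $\mathbb Q$ and over every number field.

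### Previous results

Thompson [Th] and Feit–Fong [FF] proved that $G_2(p)$ is regular over $\mathbb Q$ for primes $p\ge5$. Later work on exceptional groups, such as that of Yun [Yu] and Guralnick–Malle [GM] on $E_8(p)$, also concerns prime fields. For general $q$, the rigidity method realizes $G_2(q)$ over abelian number fields [MM, Ch. II].

Over $\mathbb Q$, the best general result for non-prime $q$ is due to Khare, Larsen and Savin [KLS]. For each prime $p$ and each $m$, there is *some* multiple $r$ of $m$ such that $G_2(p^r)$ is a Galois group over $\mathbb Q$. Their method does not determine $r$ and does not give regular extensions.

Explicit families over non-prime fields are known for classical groups; see [Me], [DR], [MM, Ch. III] and the recent paper [Ne]. Collas, Dettweiler, Reiter and Sawin [CDRS] obtain $G_2$ as a Tannaka group on elliptic curves, and name applications to the regular inverse Galois problem as a goal for future work.

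To my knowledge, no infinite family of exceptional simple groups over non-prime fields was known to be regular over $\mathbb Q$. Nor do I know of a fixed $r\geq 2$ for which $G_2(p^r)$ was known to be a Galois group over $\mathbb Q$ for infinitely many $p$.

### New results

**Theorem A.** *Let $p$ be a prime.*

1. *If $p\ge5$ and $p\not\equiv\pm1,\pm49\pmod{120}$, then $G_2(p^2)$ is regular over $\mathbb Q$.*
2. *If $p\ne3$ and $p\not\equiv\pm1,\pm8\pmod{63}$, then $G_2(p^3)$ is regular over $\mathbb Q$.*

These sets of primes have densities $7/8$ and $8/9$. The theorem covers $G_2(8)$, and both $G_2(p^2)$ and $G_2(p^3)$ for all $5\le p\le67$.

Theorem A follows from a statement over arbitrary fields of characteristic zero. Throughout the paper we assume:

> **(H)** $p\ne3$ is a prime, $n$ is a positive integer prime to $p$ that does not divide $6$, $r$ is the order of $p$ in $(\mathbb Z/n)^\times/\{\pm1\}$, and $q=p^r\ge5$.

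**Theorem B.** *Assume* (H). *Let $k$ be a field of characteristic zero over which some elliptic curve has a rational point of order $n$. Then $G_2(q)$ is regular over $k$, by a cover with at most four branch points.*

**Theorem C.** *Assume* (H). *If the quotient of $X_1(n)$ by the diamond operator $\langle p\rangle$ is isomorphic to $\mathbb P^1_{\mathbb Q}$, then $\operatorname{Aut}(G_2(q))$ is regular over $\mathbb Q$. This applies to every $q$ in Theorem A. For $p\neq3$ it also applies to*

- *$q=p^4$ with $p\equiv\pm3\pmod 8$,*
- *$q=p^6$ with $p\equiv\pm2,\pm6\pmod{13}$,*
- *$q=p^{10}$ with $p\equiv\pm2,\pm3,\pm8,\pm12\pmod{25}$.*

We do not settle the problem for all $G_2(q)$. Characteristic $3$ and $q=4$ are excluded. By Mazur's torsion theorem, Theorem B gives no non-prime $q$ over $\mathbb Q$ beyond those in Theorem A.

### Method and credit

The key idea comes from Boalch and Paluba [BP]. The six-dimensional semisimple class of $G_2$ consists of the conjugations by octonionic cube roots of unity. A triple of such elements has four invariants, and the braid group acts on them as it does on a symmetric Fricke cubic surface. Section 2 proves the version we need in every characteristic other than $3$.

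One of these surfaces is Cayley's cubic. Its torsion points correspond to dihedral covers, and hence to torsion points of elliptic curves. For $\mathrm{SL}_2$ this underlies Picard's solutions of Painlevé VI and the work of Lam and Litt [LL]. Mestre [Me] used torsion points of elliptic curves to realize groups $\mathrm{PSL}_2(p^2)$. Section 3 shows that the corresponding triples in $G_2$ generate $G_2(q)$.

The Boalch–Paluba correspondence is defined by formulas on monodromy triples, so it is not evident that it respects fields of definition. Section 4 proves that it does. The proof combines braid equivariance with a degeneration argument of the kind used in Grothendieck–Teichmüller theory [IM].

## 2. Triples of octonions

Let $\mathbb F=\overline{\mathbb F}_p$. Let $O$ be the octonion algebra over $\mathbb F$, and let $\mathrm{Fr}$ be the $p$-Frobenius coming from its split $\mathbb F_p$-form. The group $G=\operatorname{Aut}(O)$ is the connected simple algebraic group of type $G_2$, and $G_2(q)$ is the subgroup fixed by $\mathrm{Fr}^r$. Subalgebras contain $1$.

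We use the following facts, which hold in all characteristics [SV, Ch. 1].

**(O1)** The algebra $O$ has a trace $\operatorname{tr}$, a multiplicative norm $N$, and an anti-automorphism $\bar a=\operatorname{tr}(a)-a$ with $a\bar a=N(a)$. The polar form $\langle a,b\rangle=\operatorname{tr}(a\bar b)$ of $N$ is nondegenerate. We have $\operatorname{tr}(ab)=\operatorname{tr}(ba)$ and $\operatorname{tr}((ab)c)=\operatorname{tr}(a(bc))$. Any two elements generate an associative subalgebra.

**(O2)** A nondegenerate subalgebra of dimension $2$ is isomorphic to $\mathbb F\times\mathbb F$. One of dimension $4$, called a *quaternion subalgebra*, is isomorphic to $M_2(\mathbb F)$, with $\operatorname{tr}$ and $N$ the usual trace and determinant. Any isomorphism between two such subalgebras extends to an element of $G$.

**(O3)** Let $H$ be a quaternion subalgebra and let $m\in H^\perp$ with $N(m)\ne0$. Then $O=H\oplus Hm$, and for $a,b,c,d\in H$,
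$$(a+bm)(c+dm)=(ac-N(m)\bar db)+(da+b\bar c)m .$$

Put
$$W=\{w\in O:\operatorname{tr}w=-1,\ N(w)=1\}.$$
For $w\in W$ we have $w^{-1}=w^2=\bar w=-1-w$. The Gram determinant of $1,w$ is $3\ne0$, so $\mathbb F[w]$ is a nondegenerate subalgebra of dimension $2$. By (O2), $W$ is a single $G$-orbit. In particular $W$ is irreducible, and every $w\in W$ lies in a quaternion subalgebra.

**Lemma 1.** *Let $u,v\in W$ and $z=\operatorname{tr}(uv)$. Then*
$$vu=z-1-u-v-uv,\qquad v^{-1}uv=-1-u-zv-uv. \tag{1}$$
*If $z\ne2,-1$, then $1,u,v,uv$ is a basis of a quaternion subalgebra, whose multiplication table depends only on $z$.*

*Proof.* The first identity follows from $z-uv=\bar v\bar u=(1+v)(1+u)$. Next, $vu=z-u^{-1}v^{-1}$ gives $vuv=zv-u^{-1}$. Hence
$$v^{-1}uv=-uv-vuv=-uv-zv+u^{-1},$$
which is the second identity.

By the first identity and the quadratic equations for $u$ and $v$, the elements $1,u,v,uv$ span a subalgebra, with products expressed in terms of $z$ alone. Their Gram determinant is
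$$\det\begin{pmatrix}2&-1&-1&z\\-1&2&1-z&-1\\-1&1-z&2&-1\\z&-1&-1&2\end{pmatrix}=(z-2)^2(z+1)^2 .\qquad\square$$

For $w\in W$ define $T_w(a)=waw^{-1}$. In the setting of (O3), for $a\in H$ with $N(a)=1$, define
$$\iota_H(a):\ c+dm\longmapsto aca^{-1}+(da^{-1})m .$$
Substitution in (O3) shows that $\iota_H(a)\in G$. The map $\iota_H:\mathrm{SL}_2(\mathbb F)\to G$ is an injective homomorphism.

**Lemma 2.**

1. *If $w\in W\cap H$, then $T_w=\iota_H(w)$. For every $w\in W$, the map $T_w$ is an element of $G$ of order $3$, with fixed space $\mathbb F[w]$.*
2. *The map $w\mapsto T_w$ is a bijection from $W$ onto a conjugacy class $\mathcal C=\mathcal C^{-1}$ of $G$. It commutes with $\mathrm{Fr}$, and $T_{g(w)}=gT_wg^{-1}$ for $g\in G$.*
3. *If $u,v\in W$ and $\operatorname{tr}(uv)=s+s^{-1}$, then the eigenvalues of $T_uT_v$ on $O$ are*
$$1,\ 1,\ s^2,\ s^{-2},\ s,\ s,\ s^{-1},\ s^{-1}.$$
*This multiset determines $\operatorname{tr}(uv)$.*

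*Proof.* (1) The two maps agree on $H$. By (O3),
$$(w(dm))w^{-1}=((dw)m)w^{-1}=(dw^2)m=(dw^{-1})m,$$
so they agree on $Hm$. The centralizer of the non-scalar matrix $w$ in $H$ is $\mathbb F[w]$. There is no nonzero fixed vector in $Hm$, because $N(w^{-1}-1)=3\neq0$.

(2) Equivariance is clear. The map $T_w$ determines $\mathbb F[w]$, and $W\cap\mathbb F[w]=\{w,w^{-1}\}$. Since $T_{w^{-1}}=T_w^{-1}\ne T_w$, the map $w\mapsto T_w$ is injective.

(3) Put $z=\operatorname{tr}(uv)$. The claim is that the characteristic polynomial of $T_uT_v$ is
$$(Z-1)^2\,\bigl(Z^2-(z^2-2)Z+1\bigr)\,(Z^2-zZ+1)^2 .$$
If $z\ne2,-1$, then $u,v$ lie in a quaternion subalgebra $H$ and $T_uT_v=\iota_H(uv)$, which has this polynomial. Such pairs are dense in the irreducible variety $W\times W$, so the formula always holds.

Dividing by $(Z-1)^2Z^3$ gives the cubic $(V-z^2+2)(V-z)^2$ in $V=Z+Z^{-1}$. Its only multiple root is $z$. $\square$

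We identify $W^3$ with $\mathcal C^3$ by Lemma 2. Define the *invariants* $(x,y,z,b)$ of a triple $(w_1,w_2,w_3)$ by
$$x=\operatorname{tr}(w_2w_3),\quad y=\operatorname{tr}(w_1w_3),\quad z=\operatorname{tr}(w_1w_2),\quad b=\operatorname{tr}(w_1w_2w_3)-1 .$$
These are the coordinates of [BP], written without denominators. Put
$$\Delta=xyz+x^2+y^2+z^2+b(x+y+z)+b^2+b-1 .$$

**Proposition 3.** *Let $(x,y,z,b)\in\mathbb F^4$ satisfy $z\ne2,-1$ and $\Delta\ne0$. Then the triples in $W^3$ with these invariants form exactly one $G$-orbit, and each of them generates the algebra $O$.*

*Proof.* Take such a triple. Let $H$ be the quaternion subalgebra with basis $1,w_1,w_2,w_1w_2$. Write $w_3=h+m$ with $h\in H$ and $m\in H^\perp$. Since $\operatorname{tr}(am)=0$ for $a\in H$,
$$\operatorname{tr}h=-1,\quad \operatorname{tr}(w_1h)=y,\quad \operatorname{tr}(w_2h)=x,\quad \operatorname{tr}(w_1w_2h)=b+1. \tag{2}$$
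By nondegeneracy, these equations determine the coordinates of $h$.

To compute $N(h)$ we use the classical Fricke relation, an identity over $\mathbb Z$ (see [BP, §1]). Let $A,B,C\in\mathrm{SL}_2$. Write $m_1,m_2,m_3,m_4$ for the traces of $A,B,C,ABC$, and $x,y,z$ for those of $BC,AC,AB$. Then
$$\begin{aligned}
&xyz+x^2+y^2+z^2-(m_1m_4+m_2m_3)x-(m_2m_4+m_1m_3)y\\
&\qquad-(m_3m_4+m_1m_2)z+m_1m_2m_3m_4+\textstyle\sum_i m_i^2-4=0 .
\end{aligned}$$
The terms not involving $C$ add up to $z^2-m_1m_2z+m_1^2+m_2^2-4$. All other terms are homogeneous of degree $2$ in $C$. By scaling and density, the relation holds for every $C\in M_2(\mathbb F)$ once the former terms are multiplied by $\det C$.

Taking $(A,B,C)=(w_1,w_2,h)$ gives $\Delta=(1-N(h))(z^2-z-2)$. Hence
$$N(m)=1-N(h)=\frac{\Delta}{(z-2)(z+1)}\neq0 .$$
By (O3), $O=H\oplus Hm$, so the triple generates $O$. Consider the basis of $O$ formed by $1,w_1,w_2,w_1w_2$ and their products with $m$. In this basis, the multiplication table and the coordinates of the $w_i$ depend only on $(x,y,z,b)$. Thus two triples with the same invariants differ by an automorphism.

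For existence, let $\omega$ be a primitive cube root of unity. In a quaternion subalgebra $H=M_2(\mathbb F)$ take
$$w_1=\begin{pmatrix}\omega&1\\0&\omega^2\end{pmatrix},\qquad w_2=\begin{pmatrix}\omega&0\\z+1&\omega^2\end{pmatrix}.$$
Then $\operatorname{tr}(w_1w_2)=z$. Define $h$ by (2), choose $m\in H^\perp$ of norm $1-N(h)$, and put $w_3=h+m$. $\square$

The braid group $B_3$ acts on triples in any group through
$$\beta_1(g_1,g_2,g_3)=(g_2,\,g_2^{-1}g_1g_2,\,g_3),\qquad \beta_2(g_1,g_2,g_3)=(g_1,\,g_3,\,g_3^{-1}g_2g_3).$$
These moves preserve the subgroup generated by the triple. Since $T_v^{-1}T_uT_v=T_{v^{-1}uv}$, the same formulas describe the action on $W^3=\mathcal C^3$.

**Lemma 4.** *The braid moves act on the invariants by the bijections*
$$\begin{aligned}
\beta_1:(x,y,z,b)&\mapsto(-b-y-xz,\ x,\ z,\ b),\\
\beta_2:(x,y,z,b)&\mapsto(x,\ -b-z-xy,\ y,\ b).
\end{aligned} \tag{3}$$

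*Proof.* The move $\beta_1$ preserves $w_1w_2$ and $w_3$, hence $z$ and $b$. The new $y$ is $\operatorname{tr}(w_2w_3)=x$. By (1), the new $x$ is
$$\operatorname{tr}\bigl((-1-w_1-zw_2-w_1w_2)w_3\bigr)=1-y-zx-(b+1).$$
The move $\beta_2$ preserves $w_1$ and $w_2w_3$, hence $x$ and $b$. The new $z$ is $y$, and the new $y$ is
$$\operatorname{tr}\bigl(w_1(-1-w_2-xw_3-w_2w_3)\bigr)=1-z-xy-(b+1).\qquad\square$$

## 3. From dihedral triples to generators of $G_2(q)$

Fix a generator $\zeta$ of $\mu_n\subset\mathbb F^\times$. Write $c(s)=s+s^{-1}$ and $\theta=c(\zeta)$. By the definition of $r$, we have $\mathbb F_p(\theta)=\mathbb F_q$.

Let $D\subset\mathrm{GL}_2(\mathbb F)$ be the dihedral group of order $2n$ generated by the *reflections*
$$R(s)=\begin{pmatrix}0&s\\s^{-1}&0\end{pmatrix},\qquad s\in\mu_n .$$
Let $\mathcal D$ be the set of triples of reflections that generate $D$, modulo conjugation by $D$.

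For $\delta=(R(s_1),R(s_2),R(s_3))$ put $a=s_1/s_2$ and $a'=s_2/s_3$. The triple generates $D$ exactly when $a$ and $a'$ generate $\mu_n$. Define
$$I(\delta)=\bigl(-c(a'),\ -c(aa'),\ -c(a),\ 0\bigr).$$
The first three entries are the negatives of the traces of the pairwise products, so $I$ is well defined on $\mathcal D$. They form a point of Cayley's cubic $xyz+x^2+y^2+z^2=4$.

We will use the classification of the maximal subgroups of $G_2(q)$. It is due to Cooperstein [Co] for $p=2$ and to Kleidman [Kl] for odd $p$; see also Aschbacher [As].

**Maximal subgroups.** *For $p\ne3$ and $q\ge5$, every maximal subgroup of $G_2(q)$ is one of the following:*

- (i) *a parabolic subgroup;*
- (ii) *the stabilizer of a nondegenerate subalgebra of dimension $2$ (type $\mathrm{SL}_3(q).2$ or $\mathrm{SU}_3(q).2$) or of dimension $4$ (type $A_1\tilde A_1$);*
- (iii) *a conjugate of $G_2(q_0)$, where $\mathbb F_{q_0}\subsetneq\mathbb F_q$;*
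- (iv) *only for $p\ge5$: a group isomorphic to $\mathrm{PGL}_2(q)$, $2^3{\cdot}\mathrm{SL}_3(2)$, $\mathrm{PSL}_2(8)$, $\mathrm{PSL}_2(13)$ or $G_2(2)$, or, when $q=11$, to $J_1$.*

**Proposition 5.**

1. *For each $\delta\in\mathcal D$ there is exactly one class $\Phi(\delta)\in\mathcal C^3/G$ with invariants $I(\delta)$. The map $\Phi$ commutes with the braid moves and with $\mathrm{Fr}$.*
2. *Each class $\Phi(\delta)$ contains a triple that generates $G_2(q)$. This triple has trivial centralizer in $G$.*

*Proof.* (1) We have $R(s')R(s)R(s')=R(s'^2/s)$. So the braid moves act on $(a,a')$ by
$$\beta_1:(a,a')\mapsto(a,a'/a),\qquad\beta_2:(a,a')\mapsto(aa',a').$$
The identity $c(s)c(s')=c(ss')+c(s/s')$ shows that $I(\delta)$ transforms according to (3).

These two moves generate the standard action of $\mathrm{SL}_2(\mathbb Z)$ on $\mu_n^2$, which is transitive on generating pairs. Hence every $\delta$ is braid equivalent to one with $(a,a')=(\zeta,1)$. The invariants are then
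$$(x,y,z,b)=(-2,-\theta,-\theta,0). \tag{4}$$
Here $\Delta=3\neq0$. Also $z\ne2,-1$, since either equality would force $\zeta^6=1$.

Proposition 3 gives existence and uniqueness for (4). Lemma 4 transports both to every $\delta$. Uniqueness then implies that $\Phi$ commutes with the braid moves and with $\mathrm{Fr}$.

(2) It suffices to treat a triple $\mathbf w=(w_1,w_2,w_3)$ with invariants (4). An element of $G$ that commutes with each $T_{w_i}$ fixes each $w_i$. It is therefore trivial, since the $w_i$ generate $O$.

The invariants lie in $\mathbb F_q$, so $\mathrm{Fr}^r(\mathbf w)=g\mathbf w$ for some $g\in G$. By Lang's theorem, $g=\mathrm{Fr}^r(h)^{-1}h$ for some $h\in G$. Replacing $\mathbf w$ by $h\mathbf w$, we may assume that $\mathrm{Fr}^r$ fixes $\mathbf w$. Then
$$\Gamma=\langle T_{w_1},T_{w_2},T_{w_3}\rangle\subset G_2(q).$$
We show that $\Gamma$ lies in no maximal subgroup.

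*Case* (i). Suppose that $\Gamma$ lies in the parabolic subgroup $P(\nu)$ of $G$ attached to a nontrivial cocharacter $\nu$. The weights of $\nu$ grade $O$, and $O_{\ge0}$ is a proper subalgebra stable under $P(\nu)$.

Each $T_{w_i}$ is semisimple, as $p\ne3$. So there is $g_i\in P(\nu)$ such that $g_iT_{w_i}g_i^{-1}$ lies in a maximal torus containing the image of $\nu$. By Lemma 2(2), $\nu$ fixes $g_i(w_i)$, and hence $w_i\in O_{\ge0}$. This is impossible, since the $w_i$ generate $O$.

*Case* (ii). Suppose that $\Gamma$ stabilizes a nondegenerate subalgebra $B\subset O$ of dimension $2$ or $4$. An automorphism of $\mathbb F\times\mathbb F$ of order dividing $3$ is trivial, and an automorphism of $M_2(\mathbb F)$ is inner. In both cases $T_{w_i}$ fixes pointwise a subspace of $B$ of dimension at least $2$. Its whole fixed space is $\mathbb F[w_i]$, so $w_i\in B$ for all $i$. This is again impossible.

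*Case* (iii). After conjugation, the $T_{w_i}$ would be fixed by the $q_0$-Frobenius, and so would the $w_i$. Then $\theta\in\mathbb F_{q_0}$, contradicting $\mathbb F_p(\theta)=\mathbb F_q$.

*Case* (iv). Here $p\ge5$, so $x=-2$ differs from $2$ and $-1$. By Lemma 1, the elements $1,w_2,w_3,w_2w_3$ form a basis of a quaternion subalgebra $H$. Thus $w_2w_3$ is a non-scalar element of $\mathrm{SL}_2(\mathbb F)$ of trace $-2$, and it has order $2p$. So $T_{w_2}T_{w_3}=\iota_H(w_2w_3)\in\Gamma$ has order $2p$.

No group in (iv) has an element of this order:

- in $\mathrm{PGL}_2(q)$, an element of order divisible by $p$ has order $p$;
- in the next four groups, every even element order lies in $\{2,4,6,8,12\}$;
- $J_1$ has no element of order $22$.

Hence $\Gamma=G_2(q)$. $\square$

## 4. Galois equivariance

Let $U$ be the $\mathbb Q$-variety of monic separable cubic polynomials $f$, and let
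$$Y=\{(f,t)\in U\times\mathbb A^1: f(t)\ne0\}.$$
The fibre $Y_f$ is the affine line with the roots of $f$ removed. We use the base point $(f_0,\tfrac12)$, where $f_0$ has roots $0,\tfrac14,1$.

Choose standard generators $\gamma_1,\gamma_2,\gamma_3$ of the free group $F_3=\pi_1(Y_{f_0}(\mathbb C),\tfrac12)$, one around each root, such that $\gamma_1\gamma_2$ is the circle $|t|=\tfrac12$. Classically, $\pi_1(Y(\mathbb C))=F_3\rtimes B_3$, where $B_3$ acts by Artin's automorphisms. Put
$$\Lambda=\pi_1^{\text{ét}}(Y),\qquad \Lambda^{\mathrm{geo}}=\ker\bigl(\Lambda\to\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)\bigr),\qquad \Pi=\ker\bigl(\Lambda\to\pi_1^{\text{ét}}(U)\bigr).$$
By the Riemann existence theorem, $\Lambda^{\mathrm{geo}}=\widehat F_3\rtimes\widehat B_3$ and $\Pi=\widehat F_3$. Let $k\subset\mathbb C$ and $f\in U(k)$. After a choice of path, the map $\pi_1^{\text{ét}}(Y_f)\to\Lambda$ identifies the geometric fundamental group of $Y_f$ with $\Pi$.

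Let $\Gamma$ be $D$ or $G$, with the discrete topology. Both groups are locally finite. So a triple in $\Gamma$ is the same as a continuous homomorphism $\rho:\Pi\to\Gamma$, given by its values on $\gamma_1,\gamma_2,\gamma_3$. The group $\Lambda$ acts on these homomorphisms on the right, with open stabilizers, by
$$\rho^\lambda(\gamma)=\rho(\lambda\gamma\lambda^{-1}).$$
On conjugacy classes of triples, the dense subgroup $F_3\rtimes B_3$ of $\Lambda^{\mathrm{geo}}$ acts through the braid moves. Let $\chi:\Lambda\to\widehat{\mathbb Z}^\times$ be the cyclotomic character.

**Lemma 6.**

1. *For all $\lambda\in\Lambda$ and all $i$, the element $\lambda\gamma_i\lambda^{-1}$ is conjugate in $\Pi$ to $\gamma_j^{\chi(\lambda)}$ for some $j$.*
2. *Every coset of $\Lambda^{\mathrm{geo}}$ in $\Lambda$ contains an element $\lambda$ with*
$$\lambda\,\gamma_1\gamma_2\,\lambda^{-1}=(\gamma_1\gamma_2)^{\chi(\lambda)} .$$

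*Proof.* (1) For $\lambda\in\Lambda^{\mathrm{geo}}$ this follows from Artin's formulas by continuity. For $\lambda$ in the image of $\pi_1^{\text{ét}}(Y_{f_0})$ it is the branch cycle lemma [Vö, Lemma 2.8]: the Galois group acts on inertia generators through $\chi$. These two subgroups generate $\Lambda$.

(2) Consider the rational map to $Y$ given by
$$(u_1,u_2)\longmapsto\bigl(\text{the cubic with roots }0,\ u_1u_2,\ 1;\ \ t=u_1\bigr).$$
It is defined where $u_1,u_2\notin\{0,1\}$ and $u_1u_2\ne1$. So it gives both a morphism
$$S=\operatorname{Spec}\mathbb Q[[u_1,u_2]][1/u_1u_2]\longrightarrow Y$$
and a holomorphic map to $Y(\mathbb C)$ from the punctured bidisc $0<|u_1|,|u_2|<1$. The point $(\tfrac12,\tfrac12)$ maps to our base point.

By Abhyankar's lemma [SGA1, XIII, §5], every finite étale cover of $S$ is trivialized by extending constants and adjoining roots of $u_1$ and $u_2$. Therefore
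$$\pi_1^{\text{ét}}(S)=\widehat{\mathbb Z}(1)^2\rtimes\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q),$$
and the Galois group acts on all of $\widehat{\mathbb Z}(1)^2$ by the scalar $\chi$.

Take any finite étale cover of $Y$. Its points over the Puiseux-series base point of $S$ are given by algebraic, hence convergent, Puiseux series in $u_1,u_2$. Evaluating them at positive real roots identifies this fibre with the fibre over $(\tfrac12,\tfrac12)$. Under this identification, the action of $\mathbb Z(1)^2$ is the monodromy of the punctured bidisc. We obtain a homomorphism $\pi_1^{\text{ét}}(S)\to\Lambda$ over $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$, and every loop in the punctured bidisc has its class in the image of $\widehat{\mathbb Z}(1)^2$.

Now take the loop $(u_1,u_2)=(\tfrac12e^{i\phi},\tfrac12e^{-i\phi})$. Along it the cubic is constantly $f_0$, while $t$ runs around $|t|=\tfrac12$. Its class is $\gamma_1\gamma_2$. So every $\lambda$ in the image of $\pi_1^{\text{ét}}(S)$ has the required property, and this image meets every coset of $\Lambda^{\mathrm{geo}}$. $\square$

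Reflections have order $2$, and $\mathcal C=\mathcal C^{-1}$ consists of elements of order $3$. By Lemma 6(1), the action of $\Lambda$ therefore preserves both $\mathcal D$ and $\mathcal C^3/G$.

**Proposition 7.** *We have $\Phi(\delta^\lambda)=\Phi(\delta)^\lambda$ for all $\delta\in\mathcal D$ and $\lambda\in\Lambda$.*

*Proof.* The map $\Phi$ commutes with the braid moves. Since stabilizers are open, it commutes with $\Lambda^{\mathrm{geo}}$. So we may assume that $\lambda$ is as in Lemma 6(2). Write $\chi=\chi(\lambda)$, and define $\Psi:\mathcal D\to\mathcal C^3/G$ by
$$\Psi(\delta^\lambda)=\Phi(\delta)^\lambda .$$
We must show that $\Psi=\Phi$. Since $\Lambda^{\mathrm{geo}}$ is normal in $\Lambda$, the map $\Psi$ also commutes with $\Lambda^{\mathrm{geo}}$, and hence with $\beta_1$ and $\beta_2$.

We first compare the invariant $z$. Let $\delta(\gamma_1\gamma_2)$ have eigenvalues $a^{\pm1}$. Then $\delta^\lambda(\gamma_1\gamma_2)$ has eigenvalues $a^{\pm\chi}$, so
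$$z(\Phi(\delta))=c(-a),\qquad z(\Phi(\delta^\lambda))=c(-a^\chi).$$
Let $\rho$ represent $\Phi(\delta)$. The eigenvalues of $\rho(\gamma_1\gamma_2)$ are those of Lemma 2(3) with $s=-a$. So the eigenvalues of $\rho^\lambda(\gamma_1\gamma_2)=\rho(\gamma_1\gamma_2)^\chi$ are those with $s=(-a)^\chi$. As $\chi$ is odd, $(-a)^\chi=-a^\chi$. By the last assertion of Lemma 2(3), $z(\rho^\lambda)=c(-a^\chi)$. Thus
$$z\circ\Psi=z\circ\Phi\quad\text{on all of }\mathcal D .$$

By (3), the other invariants are recovered from $z$ by braid moves:
$$y=z\circ\beta_2,\qquad x=y\circ\beta_1,\qquad b=-(x\circ\beta_1)-y-xz .$$
Both $\Psi$ and $\Phi$ commute with the braid moves. Hence, in turn, they have the same $y$, the same $x$ and the same $b$. So $\Psi(\delta)$ has invariants $I(\delta)$, and Proposition 5(1) gives $\Psi(\delta)=\Phi(\delta)$. $\square$

## 5. Proofs of the theorems

Since $p\ne3$, we have $\operatorname{Aut}(G_2(q))=G_2(q)\rtimes\mathbb Z/r$, where $\mathbb Z/r$ is generated by $\mathrm{Fr}$.

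**Proposition 8.** *Let $E$ be an elliptic curve over $k\subset\mathbb C$, and let $P\in E(\bar k)$ have order $n$. Suppose that there is a homomorphism $j:\operatorname{Gal}(\bar k/k)\to\mathbb Z/r$ with*
$$\sigma P=\pm p^{\,j(\sigma)}P\quad\text{for all }\sigma .$$
*Let $k'$ be the fixed field of $\ker j$. Then there is a Galois extension $L/k(t)$ with group $G_2(q)\rtimes\operatorname{im}(j)$ and at most four branch points, such that $L\cap\bar k=k'$.*

*Proof.* The subgroup $\langle P\rangle$ is defined over $k$. Write $E/\langle P\rangle$ in the form $\eta^2=f(t)$ with $f\in U(k)$. The composite
$$E\longrightarrow E/\langle P\rangle\xrightarrow{\ t\ }\mathbb P^1$$
is defined over $k$ and is étale over $Y_f$.

Over $\bar k$ this cover is Galois. Its group is generated by translation by $P$ and by $[-1]$. Identify $\operatorname{Gal}(\bar k(E)/\bar k(t))$ with $D$ by sending these two generators to $\operatorname{diag}(\zeta,\zeta^{-1})$ and $R(1)$. The isogeny is étale and $t$ ramifies over the roots of $f$, so the inertia groups over those roots are generated by reflections. The monodromy $\delta:\Pi\to D$ therefore defines an element of $\mathcal D$.

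Let $\lambda\in\pi_1^{\text{ét}}(Y_f)$ lie over $\sigma\in\operatorname{Gal}(\bar k/k)$. Conjugation by $\sigma$ fixes $[-1]$ and takes translation by $P$ to translation by $\sigma P$. Up to an inner automorphism, it thus acts on $D$ as $\mathrm{Fr}^{j(\sigma)}$. Hence $\delta^\lambda=\mathrm{Fr}^{j(\sigma)}\circ\delta$ in $\mathcal D$.

By Proposition 5(2), choose a representative $\rho$ of $\Phi(\delta)$ with image $G_2(q)$. By Propositions 7 and 5(1), there is $g_\lambda\in G$ such that
$$\rho(\lambda\gamma\lambda^{-1})=g_\lambda\,\mathrm{Fr}^{j(\sigma)}\bigl(\rho(\gamma)\bigr)\,g_\lambda^{-1}\qquad\text{for all }\gamma\in\Pi. \tag{5}$$
The element $g_\lambda$ is unique, because $G_2(q)$ has trivial centralizer in $G$. Applying $\mathrm{Fr}^r$ to (5) and using uniqueness shows that $g_\lambda\in G_2(q)$.

Uniqueness also shows that
$$\tilde\rho:\pi_1^{\text{ét}}(Y_f)\to G_2(q)\rtimes\mathbb Z/r,\qquad\lambda\mapsto(g_\lambda,j(\sigma))$$
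is a homomorphism extending $\rho$. It is continuous, since $j$ is continuous and the stabilizer of $\rho$ is open. Its image is $G_2(q)\rtimes\operatorname{im}(j)$, and the geometric fundamental group $\Pi$ has image exactly $G_2(q)$. The extension $L$ cut out by $\tilde\rho$ has the stated properties. $\square$

**Proof of Theorem B.** The curve and its point of order $n$ are defined over a finitely generated subfield $k_0\subset k$, which we embed in $\mathbb C$. Apply Proposition 8 over $k_0$ with $j=0$. This gives a regular $G_2(q)$-extension of $k_0(t)$. Now extend scalars to $k$. $\square$

**Proof of Theorem A.** For $n\in\{5,7,8,9,12\}$ we have $X_1(n)\cong\mathbb P^1_{\mathbb Q}$, and there are elliptic curves over $\mathbb Q$ with a rational point of order $n$ [Ku]. The relevant values of $r$ are:

| $n$ | condition on $p$ | $r$ |
|---|---|---|
| $5$ | $p\equiv\pm2\pmod5$ | $2$ |
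| $8$ | $p\equiv\pm3\pmod8$ | $2$ |
| $12$ | $p\equiv\pm5\pmod{12}$ | $2$ |
| $7$ | $p\equiv\pm2,\pm3\pmod7$ | $3$ |
| $9$ | $p\equiv\pm2,\pm4\pmod9$ | $3$ |

A prime $p\ge5$ satisfies none of the first three conditions exactly when $p\equiv\pm1\pmod 5$ and $p\equiv\pm1\pmod{24}$. This means $p\equiv\pm1,\pm49\pmod{120}$.

A prime $p\ne3$ satisfies neither of the last two conditions exactly when $p\equiv\pm1\pmod7$ and $p\equiv\pm1\pmod9$. This means $p\equiv\pm1,\pm8\pmod{63}$.

So in every case of Theorem A, hypothesis (H) holds for some $n$ in the table with the required $r$, and Theorem B applies. $\square$

**Proof of Theorem C.** Let $E$ be an elliptic curve over $\mathbb Q(J)$ with transcendental $j$-invariant $J$, and let $P$ be a point of order $n$. The field of definition $k'$ of $\{\pm P\}$ is the function field of $X_1(n)$. It is regular over $\mathbb Q$, and it is Galois over the function field of $X_0(n)$ with group $(\mathbb Z/n)^\times/\{\pm1\}$ [DS, §§7.5–7.7].

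Let $k\subset k'$ be the fixed field of $\langle p\rangle$. By hypothesis, $k=\mathbb Q(s)$. Embed $k$ in $\mathbb C$. Proposition 8 applies with $j$ surjective and gives a Galois extension $L/\mathbb Q(s,t)$ with group $\operatorname{Aut}(G_2(q))$. Moreover,
$$L\cap\overline{\mathbb Q}=k'\cap\overline{\mathbb Q}=\mathbb Q .$$
So $L$ defines a geometrically irreducible Galois cover of the plane over $\mathbb Q$. By Bertini's theorem, its restriction to a general rational line is a regular realization over $\mathbb Q$.

For the values of $n$ in the table, the hypothesis holds by Lüroth's theorem. In the three further cases take $n=16$, $13$ and $25$ respectively. The stated congruences say that $p$ generates $(\mathbb Z/n)^\times/\{\pm1\}$, which has order $4$, $6$ and $10$ respectively. The quotient curve is then $X_0(n)$, which is $\mathbb P^1_{\mathbb Q}$ for these $n$. $\square$
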